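\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[sc]{mathpazo}
\usepackage{mathtools,amsthm,amssymb,thmtools,thm-restate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\declaretheorem[name=Theorem]{mainthm}
\declaretheorem[name=Corollary,sibling=mainthm]{maincor}
\declaretheorem[numberlike=equation]{lemma}
\declaretheorem[numberlike=equation]{definition}
\declaretheorem[numberlike=equation]{observation}
\declaretheorem[numberlike=equation]{fact}
\declaretheorem[unnumbered,name=Remark,style=remark]{remark*}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RO}{\mathsf{roABP}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\veca}{\boldsymbol{a}}
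\newcommand{\vecb}{\boldsymbol{b}}
\newcommand{\vecc}{\boldsymbol{c}}
\newcommand{\vect}{\boldsymbol{t}}
\newcommand{\vecx}{\boldsymbol{x}}
\newcommand{\vecy}{\boldsymbol{y}}
\newcommand{\vecz}{\boldsymbol{z}}
\newcommand{\vzero}{\boldsymbol{0}}
\newcommand{\valpha}{\boldsymbol{\alpha}}

\title{Factoring Read-Once Oblivious Algebraic Branching Programs\\ in Deterministic Quasipolynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Read-once oblivious algebraic branching programs (roABPs) are not closed under factoring or powering, so the rank methods used for this model break down once these operations are applied. We give methods that survive both operations, in characteristic zero.
\begin{itemize}
\item \textbf{Deterministic factoring:} The irreducible factors of an roABP over $\Q$, with their multiplicities, can be computed deterministically in quasipolynomial time. The factors are output as circuits. There is no restriction on the individual degree of the input or on the complexity of its factors.
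\item \textbf{Identity testing:} Constant-depth circuits whose inputs are roABPs in a common known order have explicit hitting sets of quasipolynomial size. This covers sums of products and sums of powers of such roABPs, with unbounded fan-in.
\end{itemize}
We replace Nisan's rank across a cut by the size of a constant-depth circuit whose leaves are arbitrary polynomials on either side of the cut. This measure behaves well under factoring and powering. We prove an exponential lower bound for it, and convert the lower bound into hitting sets by a recursion in the style of Nisan's generator.
\end{abstract}

\section{Introduction}

Closure under factoring is the usual route to two kinds of derandomization in algebraic complexity. It turns lower bounds into identity tests~\cite{KI04,CKS19}, and it turns identity tests into deterministic factoring algorithms~\cite{KSS15,BKRRSS25}. Circuits, formulas and constant-depth circuits all have this property in characteristic zero.

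\emph{Read-once oblivious algebraic branching programs} ($\RO$s) are in an unusual position. Their width is characterized by the rank of a matrix~\cite{Nis91}. They have a polynomial-time white-box identity test~\cite{RS05} and hitting sets of quasipolynomial size~\cite{FS13,AGKS15}. They also compute iterated matrix multiplication, which has no small constant-depth circuits~\cite{LST21}. However, Armand, Dwivedi, Hansen, Limaye, Srinivasan and Tavenas (joined by Andrews in the published version) showed that a factor of a small $\RO$ can need superpolynomial width in every order~\cite{AAD26}. They also showed that powers and discriminants can need exponential width.

These are the polynomials that a factoring algorithm has to test for zero, so hitting sets for $\RO$s do not suffice to factor $\RO$s. We ask whether the failure of closure is a real obstacle to derandomization. Up to quasipolynomial factors, it is not.

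\subsection{Main Results}

All fields have characteristic zero. For a polynomial $f$, an \emph{$f$-circuit} is a circuit whose leaves are constants or polynomials $f(\lambda\vecx+\vecc)$, where $\lambda$ is a scalar and $\vecc$ is a point. If $f$ has a small $\RO$, then so does each leaf, in the same order.

\paragraph{Factoring $\RO$s.} The input is an $\RO$ whose edge labels are written as lists of coefficients. Its bit-length therefore bounds the number of variables, the width and the degree.

\begin{restatable}[Deterministic factoring]{mainthm}{factoring}\label{thm:factoring}
There is a deterministic algorithm that, given an $\RO$ of bit-length $s$ computing a nonzero $f\in\Q[\vecx]$, runs in time $2^{(\log s)^{O(1)}}$ and outputs the irreducible factors of $f$ over $\Q$ with their multiplicities. Each factor is given by an $f$-circuit of depth $5$ and bit-length $\poly(s)$.

For every constant $\Delta$, the same holds when the input is a depth-$\Delta$ circuit whose leaves are $\RO$s in a common order. The exponents then depend on $\Delta$.
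\end{restatable}

We know of no earlier deterministic algorithm that factors general $\RO$s even in subexponential time. By~\cite{AAD26}, the output cannot consist of polynomial-size $\RO$s.

\paragraph{Identity testing for a class closed under factoring.} A \emph{split circuit} for a partition of the variables into two parts is a circuit in which each leaf is an arbitrary polynomial in the variables of one part. Nisan's rank is the least number of terms in a split circuit of the form $\sum_i A_iB_i$, with $A_i$ and $B_i$ on opposite sides. We allow any constant depth.

Let $\calC(s,\Delta)$ be the set of polynomials in $x_1,\dots,x_n$, with $n\le s$ and degree at most $s$, that have the following property. For every interval $I\subseteq[n]$, there is a split circuit of size $s$ and depth $\Delta$ for the partition into $I$ and its complement. Up to polynomial changes in $s$ and additive constants in $\Delta$, this class contains all $\RO$s in the order $x_1,\dots,x_n$ and is closed under placing constant-depth circuits on top.

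\begin{restatable}[Hitting sets]{mainthm}{hitting}\label{thm:hitting}
For every constant $\Delta$ there is a deterministic algorithm that, given $n\le s$, runs in time $2^{(\log s)^{O_\Delta(1)}}$ and outputs a set $\calH\subseteq\Z^n$ with the following property. Over every field of characteristic zero, every nonzero $n$-variate polynomial in $\calC(s,\Delta)$ is nonzero at some point of $\calH$.
\end{restatable}

The class is also closed under factoring, because of the next statement. This is essentially the theorem of Bhattacharjee, Kumar, Rai, Ramanathan, Saptharishi and Saraf~\cite{BKRRSS25}, in a form that records how $f$ is accessed. We include a short proof because our algorithm uses the explicit formula.

\begin{restatable}[Factor closure]{mainthm}{closure}\label{thm:closure}
Every divisor of a nonzero polynomial $f$ of degree at most $D$ has an $f$-circuit of depth $6$ and size $(D+1)^{O(1)}$.
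\end{restatable}

\paragraph{A lower bound for split circuits.} The generator behind Theorem~\ref{thm:hitting} is built from the following polynomial.

\begin{restatable}[Lower bound]{mainthm}{lowerbound}\label{thm:lower}
Let $d\ge1$ and $k=100d^2$. In time $2^{O(k)}$ one can compute a multilinear polynomial $H\in\Z[x_1,\dots,x_k,y_1,\dots,y_k]$, of degree at most $2d$ and with coefficients of $O(k)$ bits, with the following property. Over every field of characteristic zero, every split circuit of depth $\Delta\ge1$ for $H$ and the partition $\vecx\sqcup\vecy$ has size at least
\[
\frac{2^{d^{\gamma}/(2\Delta)}}{Cd^4},\qquad\text{where }\gamma=25^{-\Delta}
\]
and $C$ is an absolute constant.
\end{restatable}

\paragraph{Corollaries.} The first corollary concerns the operations that were shown in~\cite{AAD26} to blow up the width.

\begin{restatable}{maincor}{sumprod}\label{cor:sumprod}
Consider polynomials $\sum_{i=1}^{s}\prod_{j=1}^{s}f_{ij}$ and $\sum_{i=1}^{s}c_if_i^{e_i}$ with $e_i\le s$, where the $f_{ij}$ and $f_i$ are divisors of nonzero $\RO$s in the order $x_1,\dots,x_n$, and the width, the degree and $n$ are at most $s$. These polynomials have a hitting set that can be computed in time $2^{(\log s)^{O(1)}}$.
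\end{restatable}

\begin{restatable}{maincor}{gcdcor}\label{cor:gcd}
Given two nonzero $\RO$s $f,g$ over $\Q$ in the same order, one can decide whether $g$ divides $f$, and compute a circuit for $\gcd(f,g)$, in deterministic quasipolynomial time.
\end{restatable}

\paragraph{Related Work.} Kaplan, Shpilka and Tal~\cite{KST26} study sums of $r$ many $e$-th powers of $\RO$s. For a common order, they obtain quasipolynomial hitting sets when $r$ is polylogarithmic or when $e+1\ge(r-1)^2$. Corollary~\ref{cor:sumprod} removes both restrictions. Their result for large $e$ also allows different orders, which ours does not.

Ordinary constant-depth circuits are a special case of $\calC(s,\Delta)$. For them, subexponential hitting sets were given in~\cite{LST21,CKS19,AF22}, and subexponential factoring algorithms in~\cite{BKRSS25,BKRRSS25}. Those results do not apply to $\RO$s. Our reduction from factoring to hitting sets follows the plan of~\cite{KSS15,BKRRSS25}.

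Sparse polynomials are $\RO$s in every order. Quasipolynomial factoring algorithms are known for them when the individual degree is bounded~\cite{BSV20,CS26}, and divisibility by constant-degree polynomials was treated in~\cite{For15}. Dutta, Sinhababu and Thierauf~\cite{DST24} asked for the factors of bounded individual degree of an arbitrary sparse polynomial in quasipolynomial time. This was reduced to divisibility testing in~\cite{BKRS26}, and Corollary~\ref{cor:gcd} supplies that test over $\Q$.

Split circuits are an algebraic analogue of the polynomial hierarchy of two-party communication complexity~\cite{BFS86}.

\subsection{Proof Techniques}

\paragraph{The lower bound.} We let a polynomial act by multiplication on the algebra $\F[\vecx,\vecy]/(x_i^2,y_j^2)$. We start at an $\vecx$-degree above the middle and a $\vecy$-degree below the middle. The degrees are chosen so that each further $\vecx$-degree halves the dimension and each further $\vecy$-degree multiplies it by $2^{\sqrt2}$.

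A product acts as a composition of commuting maps. If the shrinking factors act first, the composition passes through a small space. One-sided leaves are very unbalanced, and since $\sqrt2$ is irrational, every factor of low degree is somewhat unbalanced. Hence small split circuits have low rank, whereas a greedy search finds a polynomial of nearly full rank.

The irrational ratio, and the case distinction between one large factor and many small ones, come from Limaye, Srinivasan and Tavenas~\cite{LST21}; see also~\cite{AGKST23}. The measure is a relative of shifted partial derivatives and their multilinear projections~\cite{Kay12,KLSS14}. To our recollection, the idea of letting one set of variables shrink the space and the other expand it, and then reordering the factors, appears in a preprint on homogeneous depth-five circuits~\cite{OAI26}. We use no result from that work. Our proof reaches non-homogeneous circuits of any constant depth by grouping together all terms that share a large factor, so that only products of small factors need to be counted.

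\paragraph{The generator.} The Kabanets--Impagliazzo generator~\cite{KI04} does not suit our class. It substitutes polynomials in overlapping sets of seeds for the variables, and this destroys the cut structure. We instead recycle seeds along a binary tree of intervals, as in~\cite{Nis92,INW94,FS13}.

Each interval is parametrized by $k$ private variables. To merge two neighbouring intervals, we replace the private variables of the right one, one at a time, by $H(\vecx,\vecy)$. Here $\vecx$ is the private tuple of the left interval, and $\vecy$ is a fresh seed shared by all pairs of intervals. Suppose a substitution kills the polynomial. After fixing the irrelevant variables, everything inside the pair depends only on $\vecx$ and the replaced variable $t$, and everything outside depends only on $\vecy$. We have then found a small split circuit for a multiple of $t-H$, contradicting Theorems~\ref{thm:closure} and~\ref{thm:lower}.

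\paragraph{Factoring.} We factor the restrictions of $f$ to planes through a fixed line, one plane for each point of the hitting set. The polynomials that certify irreducibility have constant-depth $f$-circuits. The hitting set therefore exposes every false factor.

\paragraph{Outline.} Section~\ref{sec:prelims} collects the definitions. Theorems~\ref{thm:closure}, \ref{thm:lower} and~\ref{thm:hitting} are proved in Sections~\ref{sec:closure}, \ref{sec:lower} and~\ref{sec:hitting}, respectively. Section~\ref{sec:factoring} contains the factoring algorithm and the corollaries.

\section{Notations and Preliminaries}\label{sec:prelims}

The field $\F$ has characteristic zero. We write $\log$ for the logarithm to base $2$ and $\Log$ for the logarithm of a formal power series with constant term $1$. For a power series $W$ in $\vecx$, we write $W_{\le N}$ for its truncation to degree $N$ in $\vecx$.

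Circuits have gates of unbounded fan-in that compute linear combinations or products. The \emph{size} is the number of wires, taken to be at least $1$. The \emph{depth} is the length of the longest path from a leaf to the output.

\subsection{\texorpdfstring{$\RO$s}{roABPs} and Split Circuits}

\begin{definition}[$\RO$]
An $\RO$ of width $w$ in the order $x_1,\dots,x_n$ is an expression $f=M_1(x_1)\cdots M_n(x_n)$. Each $M_i$ is a matrix of polynomials in $x_i$ with at most $w$ rows and $w$ columns, and the product is a $1\times1$ matrix.
\end{definition}

Other known orders are handled by renaming the variables. Split circuits and $\calC(s,\Delta)$ were defined in the introduction. The leaves of a split circuit have no restriction on their degree or complexity, and the circuits for different intervals need not be related.

\begin{observation}\label{ob:split}
Fix a partition of the variables into two parts.
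\begin{enumerate}
\item If one part is an interval, then a width-$w$ $\RO$ has a split circuit of depth $2$ and size at most $3w^2$.
\item If $f$ has a split circuit of size $s$ and depth $\Delta$, then so does $f(\lambda\vecx+\vecc)$.
\item If the leaves of a circuit of size $S$ and depth $\Delta'$ have split circuits of size $s$ and depth $\Delta$, then its output has a split circuit of size $S(s+1)$ and depth $\Delta+\Delta'$.
\end{enumerate}
\end{observation}
\begin{proof}
For (1), let $M$ be the product of the matrices in the interval, and let $L$ and $R$ be the products before and after it. Then $f=\sum_{u,v}M_{uv}\cdot(L_uR_v)$. For (2), substitute into the leaves, which remain one-sided. For (3), compose the circuits.
\end{proof}

\subsection{Interpolation and Lifting}

We use three standard facts.

\begin{fact}[Interpolation]\label{fact:interp}
If $\deg W\le D$, then every homogeneous component of $W$, and hence every truncation of $W$, is a linear combination of $W(\lambda\vecx)$ for $\lambda=0,\dots,D$. The coefficients are rational and computable in time $\poly(D)$.
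\end{fact}

\begin{fact}[Hensel's lemma]\label{fact:hensel}
Let $P\in\F[[\vecx]][t]$ be monic in $t$, and let $P(t,\vzero)=uv$ with $u,v$ monic and coprime. There is a unique factorization $P=UV$ in $\F[[\vecx]][t]$ with $U,V$ monic, $U(t,\vzero)=u$ and $V(t,\vzero)=v$.
\end{fact}

We call $U$ the \emph{lift} of $u$.

\begin{fact}[\cite{LLL82,Kal85}]\label{fact:bivariate}
Univariate and bivariate polynomials over $\Q$, given by all their coefficients, can be factored into irreducibles in deterministic polynomial time.
\end{fact}

\section{Factor Closure}\label{sec:closure}

The notation set up here is used again in Section~\ref{sec:factoring}. Let $f$ have degree $D\ge1$ and top homogeneous component $f_D$. Write $f=c\prod_ig_i^{e_i}$ with the $g_i$ irreducible and pairwise non-proportional, and put $f^\circ=\prod_ig_i$.

Fix a point $\veca$ with $f_D(\veca)\ne0$. For every divisor $g$ of $f$, the polynomial $g(\vecx+t\veca)$ has degree $\deg g$ in $t$ and a constant leading coefficient. Let $\delta(\vecx)$ be the discriminant, with respect to $t$, of the monic multiple of $f^\circ(\vecx+t\veca)$. Since $f^\circ$ is squarefree, $\delta$ is a nonzero polynomial. Its degree is at most $D^2$.

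Call a point $\vecb$ \emph{good} if $\delta(\vecb)\ne0$. Equivalently, $f(\vecb+t\veca)$ has $\deg f^\circ$ distinct roots in $\overline\F$, which is the largest possible number. For a good $\vecb$, define
\[
P(t,\vecx)\coloneqq\frac{f(\vecb+\vecx+t\veca)}{f_D(\veca)}=\prod_iP_i(t,\vecx)^{e_i},\qquad P_0(t)\coloneqq P(t,\vzero).
\]
Here $P_i$, for $i\ge1$, is the scalar multiple of $g_i(\vecb+\vecx+t\veca)$ that is monic in $t$. The $P_i$ are irreducible, because they arise from the $g_i$ by an invertible change of variables. The polynomials $P_i(t,\vzero)$ are squarefree and pairwise coprime.

The next lemma uses the familiar passage through logarithms and exponentials; compare~\cite{DSS22,AW24,BKRRSS25}.

\begin{lemma}\label{lem:lift}
Let $P_0=uv$ with $u,v$ monic and coprime, and let $U$ be the lift of $u$. Let $t_0\in\F$ satisfy $P_0(t_0)\neq0$, and let $\kappa\in\Q$ and $N\ge1$. Then
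\[
\Bigl(\bigl(U(t_0,\vecx)/u(t_0)\bigr)^{\kappa}\Bigr)_{\le N}
\]
has an $f$-circuit of depth $5$ and size $\poly(N,D)$. Over $\Q$, this circuit can be computed in time polynomial in $N$ and the bit-lengths of $\veca,\vecb,f_D(\veca),u,v,t_0,\kappa$.
\end{lemma}
\begin{proof}
In $\F(t)[[\vecx]]$ we have $\Log(P/P_0)=\Log(U/u)+\Log(V/v)$. Since $\deg_t(U-u)<\deg u$, each coefficient of $\Log(U/u)$ is a proper fraction whose denominator is a power of $u$. The same holds for $V$ and $v$.

A rational function whose denominator divides a power of $P_0$ is uniquely the sum of a polynomial, a proper fraction over a power of $u$, and a proper fraction over a power of $v$. Let $\pi$ be the linear map that returns the second summand. Applying $\pi$ to each coefficient gives
\[
\Log(U/u)=\pi\Bigl(\sum_{m\ge1}\frac{(-1)^{m-1}}{m}\cdot\frac{(P-P_0)^m}{P_0^m}\Bigr).
\]
Terms with $m>N$ do not affect the truncation to degree $N$. For $m\le N$, the polynomial $(P-P_0)^m$ has degree less than $ND$ in $t$. It therefore equals $\sum_{j=1}^{ND}\ell_j(t)\,(P(j,\vecx)-P_0(j))^m$, where the $\ell_j$ are the Lagrange polynomials for the nodes $1,\dots,ND$.

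Let $q_{mj}$ be the value at $t_0$ of $\pi\bigl((-1)^{m-1}\ell_j/(mP_0^m)\bigr)$. Then $\Log(U(t_0,\vecx)/u(t_0))$ agrees up to degree $N$ with
\[
Y(\vecx)\coloneqq\sum_{m=1}^{N}\sum_{j=1}^{ND}q_{mj}\bigl(P(j,\vecx)-P_0(j)\bigr)^m .
\]
The polynomial we want is $W_{\le N}$, where $W=\sum_{i=0}^N(\kappa Y)^i/i!$. Since $\deg W\le N^2D$, Fact~\ref{fact:interp} writes it as a linear combination of polynomials $W(\lambda\vecx)$. The resulting $f$-circuit has five layers: sum, power, sum, power, sum. Its constants come from univariate partial fractions and interpolation, which take polynomial time.
\end{proof}

\closure*
\begin{proof}
We may assume $\deg f=D\ge1$. Choose $\veca$, a good $\vecb$, and $t_0$ with $P_0(t_0)\ne0$. By uniqueness, the lift of $u=P_i(t,\vzero)^{e_i}$ is $P_i^{e_i}$. Lemma~\ref{lem:lift} with $\kappa=1/e_i$ and $N=D$ gives a depth-$5$ $f$-circuit for $P_i(t_0,\vecx)/P_i(t_0,\vzero)$. Replacing $\vecx$ by $\vecx-\vecb-t_0\veca$ gives an $f$-circuit for a nonzero scalar multiple of $g_i$. Every divisor of $f$ is a scalar times a product of at most $D$ of these.
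\end{proof}

\section{Lower Bound for Split Circuits}\label{sec:lower}

Fix $d\ge1$ and $k=100d^2$. A polynomial has \emph{bidegree} $(a,b)$ if it is homogeneous of degree $a$ in $\vecx$ and of degree $b$ in $\vecy$. We write $F_{a,b}$ for the component of $F$ of bidegree $(a,b)$. The \emph{weight} of this bidegree is
\[
\omega(a,b)\coloneqq\sqrt2\,b-a .
\]
For nonnegative integers $a,b$ that are not both zero, $2b^2-a^2$ is a nonzero integer. Hence
\begin{equation}\label{eq:irr}
|\omega(a,b)|=\frac{|2b^2-a^2|}{\sqrt2\,b+a}\ge\frac1{2(a+b)} .
\end{equation}

\subsection{The measure}

Let $\Lambda=\F[\vecx,\vecy]/(x_1^2,\dots,x_k^2,y_1^2,\dots,y_k^2)$, and let $\beta=1/(1+2^{\sqrt2})=0.2728\ldots$. Fix integers $A$ and $B$ within distance $1$ of $\frac23(k+1)$ and $\beta(k+1)$, respectively. For $0\le i,j\le d$, let $M_{i,j}$ be the part of $\Lambda$ of bidegree $(A+i,B+j)$. Its dimension is $\binom k{A+i}\binom k{B+j}$. For real $i,j$, put
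\[
\mu(i,j)\coloneqq m_0\,2^{\omega(i,j)},\qquad m_0\coloneqq\dim M_{0,0}.
\]

\begin{lemma}\label{lem:dim}
For $0\le i,j\le d$, we have $\mu(i,j)/2\le\dim M_{i,j}\le2\mu(i,j)$.
\end{lemma}
\begin{proof}
Let $\varphi(z)=\log\frac{1-z}{z}$. Then
\[
\log\binom k{h+1}-\log\binom kh=\varphi\Bigl(\frac{h+1}{k+1}\Bigr).
\]
We have $\varphi(2/3)=-1$ and $\varphi(\beta)=\sqrt2$, and $|\varphi'|\le8$ on $[1/4,3/4]$. For $A\le h<A+d$, the argument $\frac{h+1}{k+1}$ is within $2d/k\le0.02$ of $2/3$. For $B\le h<B+d$, it is within $2d/k$ of $\beta$. So each of the at most $2d$ steps from $M_{0,0}$ to $M_{i,j}$ changes the logarithm of the dimension by $-1$ or $\sqrt2$, up to an error of $16d/k$. The total error is at most $32d^2/k<1$.
\end{proof}

\begin{definition}[Relative rank]
Let $F$ have bidegree $(a,b)$ with $a,b\le d$. Multiplication by $F$ maps $M_{i,j}$ to $M_{i+a,j+b}$. Define
\[
\rho(F)\coloneqq\max_{0\le i\le d-a,\ \ 0\le j\le d-b}\ \frac{\rank\bigl(F\colon M_{i,j}\to M_{i+a,j+b}\bigr)}{\mu(i+a/2,\,j+b/2)} .
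\]
\end{definition}

Below, $\omega(F)$ denotes the weight of the bidegree of $F$.

\begin{lemma}\label{lem:rho}
The following hold whenever all bidegrees involved, including those of the products, lie in $\{0,\dots,d\}^2$.
\begin{enumerate}
\item If $F$ and $G$ have the same bidegree, then $\rho(cF+c'G)\le\rho(F)+\rho(G)$ for all $c,c'\in\F$.
\item $\rho(GK)\le\rho(G)$.
\item $\rho(F_1\cdots F_m)\le2\cdot2^{-\frac12\sum_h|\omega(F_h)|}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is subadditivity of rank. For the other parts, fix a source space $M_{i,j}$ and put $\mu_0=\mu(i,j)$. The factors commute, so they may be applied in any order.

For (2), the denominator in $\rho(GK)$ is $\mu_0 2^{(\omega(G)+\omega(K))/2}$. If $\omega(K)\le0$, apply $K$ first. The rank is then at most $\rho(G)\,\mu_0 2^{\omega(K)+\omega(G)/2}$. If $\omega(K)>0$, apply $G$ first. The rank is then at most $\rho(G)\,\mu_0 2^{\omega(G)/2}$. In both cases the ratio is at most $\rho(G)\,2^{-|\omega(K)|/2}$.

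For (3), let $\omega_-$ be the sum of the negative weights and $\omega_+$ the sum of the others. Apply the factors of negative weight first. By Lemma~\ref{lem:dim}, the map passes through a space of dimension at most $2\mu_0 2^{\omega_-}$. The denominator is $\mu_0 2^{(\omega_-+\omega_+)/2}$.
\end{proof}

\subsection{Small split circuits have small relative rank}

For an integer $\ell\ge0$, let $\gamma_\ell=5^{-\ell}$. For any polynomial $F$, let $\|F\|_\ell$ be the least $N\ge1$ such that
\[
\rho(F_{a,b})\le N\cdot2^{-\frac12(a+b)^{\gamma_\ell}}\qquad\text{for all }0\le a,b\le d\text{ with }(a,b)\ne(0,0).
\]
This quantity depends only on the terms of $F$ of degree at most $2d$, and $\|F\|_{\ell+1}\le\|F\|_\ell$. By Lemma~\ref{lem:rho}(1),
\begin{equation}\label{eq:sum}
\Bigl\|\sum_{h=1}^mc_hF_h\Bigr\|_\ell\le m\cdot\max_h\|F_h\|_\ell .
\end{equation}
If $F$ involves only $\vecx$ or only $\vecy$, then its nonzero components satisfy $|\omega(a,b)|\ge a+b$. Lemma~\ref{lem:rho}(3) with a single factor then gives $\|F\|_0\le2$.

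The main step is the following lemma. Its bound does not depend on the degree of $\Phi$.

\begin{lemma}\label{lem:power}
There is an absolute constant $C_1$ such that $\|\Phi(F)\|_{\ell+1}\le C_1d^2\,\|F\|_\ell$ for every polynomial $F$, every univariate polynomial $\Phi$ and every $\ell\ge0$.
\end{lemma}
\begin{proof}
Let $N=\|F\|_\ell$. Fix $(a,b)\ne(0,0)$ with $a,b\le d$, and put $e=a+b$ and $E=e^{1/5}$. The component $\Phi(F)_{a,b}$ is a linear combination of products of components $F_{i,j}$ with $(i,j)\ne(0,0)$, where the bidegrees in each product add up to $(a,b)$. Call $F_{i,j}$ \emph{large} if $i+j>E$, and \emph{small} otherwise.

Assign each product that has a large factor to one such factor. These products then add up to $\sum F_{i,j}K^{(i,j)}$, where the sum is over at most $(d+1)^2$ large components and $K^{(i,j)}$ has bidegree $(a-i,b-j)$. By Lemma~\ref{lem:rho}(1) and (2), this part has relative rank at most
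\[
(d+1)^2\,N\,2^{-\frac12E^{\gamma_\ell}}=(d+1)^2\,N\,2^{-\frac12e^{\gamma_{\ell+1}}} .
\]

The remaining products have only small factors. There are at most $E(E+3)/2\le2E^2$ small components, and each occurs in a product at most $e$ times. So there are at most $(e+1)^{2E^2}$ distinct such products. Each has at least $e/E$ factors, and by~\eqref{eq:irr} each factor has weight at least $1/(2E)$ in absolute value. By Lemma~\ref{lem:rho}(1) and (3), this part has relative rank at most
\[
(e+1)^{2E^2}\cdot2\cdot2^{-e/(4E^2)}=2^{\,1+2e^{2/5}\log(e+1)-e^{3/5}/4}\le C_0\,2^{-\frac12e^{1/5}}
\]
for an absolute constant $C_0$. Since $\gamma_{\ell+1}\le1/5$, we obtain $\|\Phi(F)\|_{\ell+1}\le(d+1)^2N+C_0$. Take $C_1=4+C_0$.
\end{proof}

\begin{lemma}\label{lem:upper}
Let $H$ have bidegree $(a,b)\ne(0,0)$ with $a,b\le d$. If $H$ has a split circuit of size $S$ and depth $\Delta$ for the partition $\vecx\sqcup\vecy$, then
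\[
\rho(H)\le2\,(C_1^2d^4S)^{\Delta}\cdot2^{-\frac12(a+b)^{\gamma_{2\Delta}}} .
\]
\end{lemma}
\begin{proof}
Choose a point at which no nonzero polynomial computed at a gate or leaf vanishes, and translate this point to the origin. The leaves remain one-sided, and the component of the output of bidegree $(a,b)$ is still $H$. Every gate now computes either zero or a polynomial with nonzero constant term.

We show by induction on $h$ that a gate of depth at most $h$ computes a polynomial $F$ with $\|F\|_{2h}\le2(C_1^2d^4S)^h$. We have seen this for leaves. For sum gates it follows from~\eqref{eq:sum}, and for the zero polynomial it is trivial.

Consider a nonzero product $F=F_1\cdots F_m$, where $m\le S$, and let $c_i$ be the constant term of $F_i$. Then
\[
F=c_1\cdots c_m\cdot\exp\Bigl(\sum_{i=1}^m\Log(F_i/c_i)\Bigr).
\]
Modulo terms of degree greater than $2d$, both $\Log$ and $\exp$ may be replaced by univariate polynomials. Applying Lemma~\ref{lem:power}, then~\eqref{eq:sum}, then Lemma~\ref{lem:power} again gives
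\[
\|F\|_{2h}\le C_1^2d^4S\cdot\max_i\|F_i\|_{2h-2}. \qedhere
\]
\end{proof}

\subsection{A polynomial of large relative rank}

The search below is the standard greedy approximation to the maximum rank in a space of matrices~\cite{Fla62,BJP18}.

\begin{lemma}\label{lem:greedy}
Let $a=d$, and let $b$ be the integer nearest to $d/\sqrt2$. In time $2^{O(k)}$ one can compute a multilinear $H\in\Z[\vecx,\vecy]$ of bidegree $(a,b)$, with coefficients of $O(k)$ bits, such that $\rho(H)\ge1/10$ over every field of characteristic zero.
\end{lemma}
\begin{proof}
View polynomials of bidegree $(a,b)$ as linear maps $M_{0,0}\to M_{a,b}$, and let $m_1=\dim M_{a,b}$. Since $|\omega(a,b)|<1$, Lemma~\ref{lem:dim} gives $m_1\ge m_0/4$. The rank of an integer matrix is the same over all fields of characteristic zero, so we work over $\Q$.

Start with $H=0$. While there are a multilinear monomial $\nu$ of bidegree $(a,b)$ and an integer $1\le c\le m_0+1$ with $\rank(H+c\nu)>\rank(H)$, replace $H$ by $H+c\nu$. There are at most $m_0\le4^k$ updates, so the time and the coefficients are as claimed. Let $r$ be the final rank, and let $K$ be the kernel of the final $H$.

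We claim that $\nu K$ lies in the image of $H$ for every such $\nu$. Suppose instead that $v\in K$ and $\nu v$ is outside the image. Choose $v_1,\dots,v_r$ such that the $Hv_i$ form a basis of the image. The vectors
\[
(H+c\nu)v_1,\ \dots,\ (H+c\nu)v_r,\ \nu v
\]
are independent for $c=0$, and hence for all but at most $r$ values of $c$. Since $(H+c\nu)v=c\nu v$, some $c\in\{1,\dots,m_0+1\}$ increases the rank. This contradicts termination.

Now use the lexicographic order on monomials. Let $\mathcal L$ be the set of leading monomials of nonzero elements of $K$, so that $|\mathcal L|=m_0-r$. If $v\in K$ has leading monomial $\lambda$, and $\nu$ shares no variable with $\lambda$, then $\nu v$ has leading monomial $\nu\lambda$ in $\Lambda$. So every monomial of $M_{a,b}$ that is divisible by a member of $\mathcal L$ is a leading monomial of the image of $H$. There are therefore at most $r$ such monomials.

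The divisibility graph between the monomials of $M_{0,0}$ and those of $M_{a,b}$ is biregular and has at least one edge. Hence $\mathcal L$ has at least $|\mathcal L|\,m_1/m_0$ neighbours, which gives $r/m_1\ge(m_0-r)/m_0$. Thus
\[
r\ge\frac{m_0m_1}{m_0+m_1}\ge\frac{m_0}5 .
\]
Since $\mu(a/2,b/2)\le2m_0$, we conclude that $\rho(H)\ge1/10$.
\end{proof}

\lowerbound*
\begin{proof}
Take $H$ from Lemma~\ref{lem:greedy}. Its degree is between $d$ and $2d$, and $\gamma_{2\Delta}=\gamma$. If it has a split circuit of size $S$ and depth $\Delta$, then Lemma~\ref{lem:upper} gives $(C_1^2d^4S)^\Delta\ge2^{d^\gamma/2}/20$. The theorem follows with $C=20C_1^2$.
\end{proof}

\section{Hitting Sets}\label{sec:hitting}

Fix $\Delta$ and $s\ge2$. Let $K$ be a sufficiently large constant depending only on $\Delta$, and set
\[
\gamma=25^{-\Delta-6},\qquad d=\bigl\lceil(K\log s)^{2/\gamma}\bigr\rceil,\qquad k=100d^2,\qquad L=\lceil\log s\rceil,\qquad D=s\,(2d)^L .
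\]
Let $H$ be the polynomial of Theorem~\ref{thm:lower} for this $d$.

\subsection{Multiples are hard}

\begin{lemma}\label{lem:multiples}
Let $R(\vecx,t,\vecy)$ be a nonzero polynomial of degree at most $D$ that has a split circuit of size $s$ and depth $\Delta$ for the partition $(\vecx,t)\sqcup\vecy$. Then $R(\vecx,H(\vecx,\vecy),\vecy)\ne0$.
\end{lemma}
\begin{proof}
Otherwise $t-H$ divides $R$. By Theorem~\ref{thm:closure} and Observation~\ref{ob:split}, $t-H$ has a split circuit of depth $\Delta+6$ and size $S\le s(D+1)^{O(1)}$. Setting $t=0$ gives such a circuit for $-H$, and hence for $H$ up to a constant factor in size. Theorem~\ref{thm:lower} then gives
\[
\frac{(K\log s)^2}{2\Delta+12}\le\frac{d^\gamma}{2\Delta+12}\le\log(Cd^4S)+O(1)=O_\Delta\bigl(\log s\cdot\log(K\log s)\bigr).
\]
The implied constant does not depend on $K$ or $s$. So this is false for all $s\ge2$ once $K$ is large enough.
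\end{proof}

\subsection{Merging neighbouring intervals}

For a $k$-tuple $\vecz$ and a list $\valpha=(\valpha_1,\dots,\valpha_k)$ of $k$-tuples, define
\[
E(\vecz,\valpha)\coloneqq\bigl(H(\vecz,\valpha_1),\dots,H(\vecz,\valpha_k)\bigr).
\]
The point of the next lemma is that a single $\valpha$ serves all pairs.

\begin{lemma}[Merging Lemma]\label{lem:merge}
Let $g(\vecz^1,\vect^1,\dots,\vecz^m,\vect^m)$ be a nonzero polynomial of degree at most $D/(2d)$, where each $\vecz^p$ and each $\vect^p$ is a $k$-tuple of variables. Suppose that, for every $p$, it has a split circuit of size $s$ and depth $\Delta$ for the partition into the pair $(\vecz^p,\vect^p)$ and the remaining variables. Then there is $\valpha\in(\F^k)^k$ such that
\[
g\bigl(\vecz^1,E(\vecz^1,\valpha),\dots,\vecz^m,E(\vecz^m,\valpha)\bigr)\ne0 .
\]
\end{lemma}
\begin{proof}
We choose $\valpha_1,\dots,\valpha_k$ in turn. Let $g_j$ be obtained from $g$ by substituting $t^p_i=H(\vecz^p,\valpha_i)$ for all $p$ and all $i\le j$. Each substitution stays within one pair, so $g_j$ still has split circuits of size $s$ and depth $\Delta$ for every pair. Assuming $g_{j-1}\ne0$, we find $\valpha_j$ with $g_j\ne0$.

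Let $\vecy$ be a $k$-tuple of new variables. For $0\le p\le m$, let $R_p$ be obtained from $g_{j-1}$ by substituting $t^q_j=H(\vecz^q,\vecy)$ for all $q\le p$. Each $R_p$ arises from $g$ by one simultaneous substitution of polynomials of degree at most $2d$, so $\deg R_p\le D$. If $R_m\ne0$, we can take $\valpha_j$ to be any value of $\vecy$ that keeps it nonzero.

Suppose instead that $R_m=0$. Since $R_0\ne0$, there is a $p$ with $R_{p-1}\ne0$ and $R_p=0$. Write $\vecx=\vecz^p$ and $t=t^p_j$. Fix all variables other than $\vecx,t,\vecy$ to constants in such a way that $R_{p-1}$ remains nonzero, and call the result $R(\vecx,t,\vecy)$. Then $R(\vecx,H(\vecx,\vecy),\vecy)=0$.

Make the same substitutions in the split circuit of $g_{j-1}$ for the $p$-th pair. A leaf in the variables of this pair becomes a polynomial in $(\vecx,t)$. A leaf in the remaining variables becomes a polynomial in $\vecy$ alone, because every $\vecz^q$ with $q\ne p$ has been fixed. So $R$ has a split circuit of size $s$ and depth $\Delta$ for $(\vecx,t)\sqcup\vecy$. This contradicts Lemma~\ref{lem:multiples}.
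\end{proof}

\subsection{The generator}

Define polynomial maps $G_\ell$, with $k2^\ell$ coordinates, by $G_0(\vecz)=\vecz$ and
\[
G_{\ell+1}(\vecz;\valpha^1,\dots,\valpha^{\ell+1})\coloneqq\Bigl(G_\ell(\vecz;\valpha^1,\dots,\valpha^\ell),\ \ G_\ell\bigl(E(\vecz,\valpha^{\ell+1});\valpha^1,\dots,\valpha^\ell\bigr)\Bigr).
\]
The map $G_\ell$ has integer coefficients, $k+k^2\ell$ inputs, and degree at most $(2d)^\ell$.

\hitting*
\begin{proof}
Let $f\in\calC(s,\Delta)$ be nonzero. Append unused variables so that $f$ has $k2^L$ variables. It still has a split circuit of size $s$ and depth $\Delta$ for every interval.

We show by induction on $\ell\le L$ that there are constants $\valpha^1,\dots,\valpha^\ell$ for which
\[
f_\ell\bigl(\vecz^1,\dots,\vecz^{2^{L-\ell}}\bigr)\coloneqq f\Bigl(G_\ell(\vecz^1;\valpha^1,\dots,\valpha^\ell),\ \dots,\ G_\ell(\vecz^{2^{L-\ell}};\valpha^1,\dots,\valpha^\ell)\Bigr)
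\]
is nonzero. For $\ell=0$ this polynomial is $f$.

Let $\ell<L$, so that $\deg f_\ell\le s(2d)^\ell\le D/(2d)$. The pair $(\vecz^{2p-1},\vecz^{2p})$ determines the arguments of $f$ in one interval, and the other arguments do not depend on it. The split circuit of $f$ for this interval therefore gives a split circuit of $f_\ell$ for this pair. Lemma~\ref{lem:merge} provides $\valpha^{\ell+1}$ such that $f_\ell$ remains nonzero under the substitutions $\vecz^{2p}=E(\vecz^{2p-1},\valpha^{\ell+1})$. After renaming the variables, the result is $f_{\ell+1}$.

Hence $f\circ G_L$ is a nonzero polynomial of degree at most $D$ in $k+k^2L$ variables. It is nonzero at some point of the grid $\{0,\dots,D\}^{k+k^2L}$. Let $\calH$ be the image of this grid under the first $n$ coordinates of $G_L$.

The set $\calH$ depends on neither $f$ nor the field. Since $k$, $L$ and $\log D$ are $(\log s)^{O_\Delta(1)}$, it has $2^{(\log s)^{O_\Delta(1)}}$ points. Computing $H$ takes time $2^{O(k)}$. Each application of $H$ multiplies the bit-length of its arguments by at most $2d$ and adds $O(k)$, so the points have bit-length $(2d)^L\poly(k,\log D)$. The running time is therefore as claimed.
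\end{proof}

\section{Deterministic Factoring and Corollaries}\label{sec:factoring}

\subsection{The polynomials to be tested}

We return to the notation of Section~\ref{sec:closure}, with $\F=\Q$ and $D=\deg f\ge1$. For a factorization $P_0=uv$ into coprime monic polynomials, with lifts $U$ and $V$, define
\[
Z_u(t,\vecx)\coloneqq U_{\le D}\cdot V_{\le D}-P .
\]

\begin{lemma}\label{lem:tests}
Each of the following polynomials has degree $\poly(D)$ and has an $f$-circuit over $\overline\Q$ of constant depth and size $\poly(D)$:
\begin{enumerate}
\item the top component $f_D$;
\item the discriminant $\delta$;
\item $Z_u(t_0,\vecx)$, for every $u$ as above and every $t_0\in\Q$ with $P_0(t_0)\ne0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is Fact~\ref{fact:interp}. Part (3) is Lemma~\ref{lem:lift} with $\kappa=1$ and $N=D$, applied to $u$ and to $v$.

For (2), take any good $\vecb$. The polynomial $\prod_iP_i(t,\vzero)$ is squarefree. By Hensel's lemma over $\overline\Q$, we have $\prod_iP_i=\prod_\theta(t-\phi_\theta)$, where $\theta$ ranges over the distinct roots of $P_0$ and $\phi_\theta$ is a power series with constant term $\theta$. If $\theta$ has multiplicity $e$ in $P_0$, then the lift of $(t-\theta)^e$ is $(t-\phi_\theta)^e$. Lemma~\ref{lem:lift} with $\kappa=1/e$ and $N=D^2$ thus gives a constant-depth $f$-circuit for $(\phi_\theta)_{\le D^2}$.

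Now $\delta(\vecb+\vecx)=\prod_{\{\theta,\theta'\}}(\phi_\theta-\phi_{\theta'})^2$, and this polynomial has degree at most $D^2$. So we may truncate the roots to degree $D^2$, form the product, and truncate once more using Fact~\ref{fact:interp}. Finally, translate by $-\vecb$.
\end{proof}

\subsection{The algorithm}

\factoring*
\begin{proof}
An $\RO$ is the case $\Delta=0$ of the second statement, so we prove that statement. The polynomial $f$ has degree $s^{O_\Delta(1)}$ and can be evaluated at rational points in polynomial time. By interpolation, we can compute its restrictions to lines and planes.

By Observation~\ref{ob:split}, $f$ and all the polynomials in Lemma~\ref{lem:tests} belong to $\calC(s',\Delta')$ over $\overline\Q$. Here $s'=s^{O_\Delta(1)}$ and $\Delta'=\Delta+O(1)$ depend only on $s$ and $\Delta$. Let $\calH$ be the hitting set of Theorem~\ref{thm:hitting} for this class.

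\medskip\noindent\emph{Step 1: a direction.} Choose $\veca\in\calH$ maximizing the degree of the univariate polynomial $f(t\veca)$. By Lemma~\ref{lem:tests}(1), the maximum is $D=\deg f$, and $f_D(\veca)\ne0$. If $D=0$, there is nothing to factor. Otherwise, replace the coordinates of $\veca$ one at a time by values in $\{0,\dots,D\}$, keeping $\deg f(t\veca)=D$. This is possible because $f_D$ has degree $D$.

\medskip\noindent\emph{Step 2: a good point.} Choose $\vecb\in\calH$ maximizing the number of distinct complex roots of $f(\vecb+t\veca)$. This number is found by a univariate gcd computation. By Lemma~\ref{lem:tests}(2), $\calH$ contains a good point, so $\vecb$ is good. Since $\deg\delta\le D^2$, we can replace its coordinates one at a time by values in $\{0,\dots,D^2\}$ while keeping the number of distinct roots.

\medskip\noindent\emph{Step 3: grouping the univariate factors.} Factor $P_0=\prod_jp_j^{m_j}$ into distinct monic irreducibles over $\Q$. For each $\vecc\in\calH$, factor the bivariate polynomial $P(t,T\vecc)$ over $\Q$, normalizing the factors to be monic in $t$. Form a graph on the indices $j$. Join $j$ and $j'$ if, for some $\vecc$, some irreducible factor $W(t,T)$ has $W(t,0)$ divisible by both $p_j$ and $p_{j'}$.

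\medskip\noindent\emph{Correctness of the grouping.} Since $\vecb$ is good, each $p_j$ divides exactly one $P_i(t,\vzero)$, and then $m_j=e_i$. Let $J_i$ be the set of indices $j$ that belong to $P_i$. We claim that the sets $J_i$ are the connected components of the graph.

Each factor $W$ divides some $P_i(t,T\vecc)$, so every edge lies within one $J_i$. Conversely, let $J$ be a connected component. Put $u=\prod_{j\in J}p_j^{m_j}$ and $v=P_0/u$, with lifts $U$ and $V$.

Fix $\vecc\in\calH$. For every irreducible factor $W$ of $P(t,T\vecc)$, the polynomial $W(t,0)$ is coprime to $u$ or coprime to $v$. Collecting the factors accordingly gives $P(t,T\vecc)=U'V'$ in $\Q[t,T]$, where $U',V'$ are monic in $t$ and reduce to $u,v$ at $T=0$. By uniqueness in Fact~\ref{fact:hensel}, $U'=U(t,T\vecc)$ and $V'=V(t,T\vecc)$. These have degree at most $D$ in $T$, so they equal $U_{\le D}(t,T\vecc)$ and $V_{\le D}(t,T\vecc)$. Setting $T=1$ gives $Z_u(t,\vecc)=0$.

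This holds for every $\vecc\in\calH$. By Lemma~\ref{lem:tests}(3), $Z_u(t_0,\vecx)=0$ for all but finitely many $t_0\in\Q$, and hence $Z_u=0$. So $U_{\le D}$ is a polynomial divisor of $P$ that is monic in $t$. It is therefore a product of powers of the $P_i$. Since it reduces to $u$ at $\vecx=\vzero$, the set $J$ is a union of sets $J_i$. This proves the claim.

\medskip\noindent\emph{Step 4: output.} Choose $t_0\in\{0,\dots,D\}$ with $P_0(t_0)\ne0$. For each component $J_i$, we know the multiplicity $e_i$ and the polynomial $u=\prod_{j\in J_i}p_j^{e_i}=P_i(t,\vzero)^{e_i}$. As in the proof of Theorem~\ref{thm:closure}, apply Lemma~\ref{lem:lift} with $\kappa=1/e_i$ and $N=D$, and translate by $-\vecb-t_0\veca$. This gives a depth-$5$ $f$-circuit for a nonzero scalar multiple of $g_i$. Its bit-length is $\poly(s)$, because $\veca$ and $\vecb$ have small coordinates.

\medskip\noindent By Fact~\ref{fact:bivariate}, the total time is polynomial in $s$ and in the bit-length of $\calH$.
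\end{proof}

\begin{remark*}
The algorithm uses the input only through evaluations, together with the variable order and the bounds $s$ and $\Delta$.
\end{remark*}

\subsection{Proofs of the corollaries}

\sumprod*
\begin{proof}
By Theorem~\ref{thm:closure} and Observation~\ref{ob:split}, these polynomials belong to $\calC(s^{O(1)},O(1))$. Apply Theorem~\ref{thm:hitting}.
\end{proof}

\gcdcor*
\begin{proof}
Run the algorithm of Theorem~\ref{thm:factoring} on the product $fg$. Consider the irreducible factor that corresponds to a component $J$, and take any $j\in J$. Since $\vecb$ is good for $fg$, the multiplicities of this factor in $f$ and in $g$ equal the multiplicities of $p_j$ in $f(\vecb+t\veca)$ and in $g(\vecb+t\veca)$. Comparing them decides divisibility. Taking their minima gives the gcd as a product of the output circuits.
\end{proof}

\section{Conclusions and Open Problems}

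Factoring and powering take us outside the class of small $\RO$s, but they keep us inside a class that still has quasipolynomial hitting sets. This is enough to factor $\RO$s deterministically in quasipolynomial time.

We do not settle the question in~\cite{AAD26} of whether, in characteristic zero, a factor of a polynomial-size $\RO$ of polynomial degree can require exponential width. Our results show that such an example would not obstruct identity testing or factoring.

Our generator needs to know the variable order. Can this be avoided, as it can for a single $\RO$~\cite{AGKS15}? Our use of logarithms also restricts the results to characteristic zero, and it would be interesting to have them over small finite fields.

Finally, the exponent of $\log s$ in Theorem~\ref{thm:factoring} is a very large constant, which we made no attempt to optimize. The white-box identity test for $\RO$s runs in polynomial time. Is there also a deterministic polynomial-time algorithm for factoring them, or even for testing divisibility?

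\begin{thebibliography}{BKRRSS25}
\small
\bibitem[AAD+26]{AAD26} R.~Andrews, J.~Armand, P.~Dwivedi, M.~R.~D.~Hansen, N.~Limaye, S.~Srinivasan and S.~Tavenas. On closure properties of read-once oblivious algebraic branching programs. \emph{ITCS}, 2026. Preliminary version by the last six authors: arXiv:2509.10725.
\bibitem[AF22]{AF22} R.~Andrews and M.~A.~Forbes. Ideals, determinants, and straightening: proving and using lower bounds for polynomial ideals. \emph{STOC}, 2022.
\bibitem[AGKS15]{AGKS15} M.~Agrawal, R.~Gurjar, A.~Korwar and N.~Saxena. Hitting-sets for ROABP and sum of set-multilinear circuits. \emph{SIAM J. Comput.}, 2015.
\bibitem[AGKST23]{AGKST23} P.~Amireddy, A.~Garg, N.~Kayal, C.~Saha and B.~Thankey. Low-depth arithmetic circuit lower bounds: bypassing set-multilinearization. \emph{ICALP}, 2023.
\bibitem[AW24]{AW24} R.~Andrews and A.~Wigderson. Constant-depth arithmetic circuits for linear algebra problems. \emph{FOCS}, 2024.
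\bibitem[BFS86]{BFS86} L.~Babai, P.~Frankl and J.~Simon. Complexity classes in communication complexity theory. \emph{FOCS}, 1986.
\bibitem[BJP18]{BJP18} M.~Bl\"aser, G.~Jindal and A.~Pandey. A deterministic PTAS for the commutative rank of matrix spaces. \emph{Theory of Computing}, 2018.
\bibitem[BKRRSS25]{BKRRSS25} S.~Bhattacharjee, M.~Kumar, S.~S.~Rai, V.~Ramanathan, R.~Saptharishi and S.~Saraf. Closure under factorization from a result of Furstenberg. arXiv:2506.23214.
\bibitem[BKRS26]{BKRS26} S.~Bhattacharjee, R.~Kothary, S.~S.~Rai and S.~Saraf. Deterministic algorithms for low individual degree factors of sparse polynomials. arXiv:2606.27293.
\bibitem[BKRSS25]{BKRSS25} S.~Bhattacharjee, M.~Kumar, V.~Ramanathan, R.~Saptharishi and S.~Saraf. Deterministic factorization of constant-depth algebraic circuits in subexponential time. arXiv:2504.08063.
\bibitem[BSV20]{BSV20} V.~Bhargava, S.~Saraf and I.~Volkovich. Deterministic factorization of sparse polynomials with bounded individual degree. \emph{J. ACM}, 2020.
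\bibitem[CKS19]{CKS19} C.-N.~Chou, M.~Kumar and N.~Solomon. Closure results for polynomial factorization. \emph{Theory of Computing}, 2019.
\bibitem[CS26]{CS26} A.~Chuyoon and A.~Shpilka. On factorization of sparse polynomials of bounded individual degree. arXiv:2603.07589.
\bibitem[DSS22]{DSS22} P.~Dutta, N.~Saxena and A.~Sinhababu. Discovering the roots: uniform closure results for algebraic classes under factoring. \emph{J. ACM}, 2022.
\bibitem[DST24]{DST24} P.~Dutta, A.~Sinhababu and T.~Thierauf. Derandomizing multivariate polynomial factoring for low degree factors. \emph{RANDOM}, 2024.
\bibitem[Fla62]{Fla62} H.~Flanders. On spaces of linear transformations with bounded rank. \emph{J. London Math. Soc.}, 1962.
\bibitem[For15]{For15} M.~A.~Forbes. Deterministic divisibility testing via shifted partial derivatives. \emph{FOCS}, 2015.
\bibitem[FS13]{FS13} M.~A.~Forbes and A.~Shpilka. Quasipolynomial-time identity testing of non-commutative and read-once oblivious algebraic branching programs. \emph{FOCS}, 2013.
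\bibitem[INW94]{INW94} R.~Impagliazzo, N.~Nisan and A.~Wigderson. Pseudorandomness for network algorithms. \emph{STOC}, 1994.
\bibitem[Kal85]{Kal85} E.~Kaltofen. Polynomial-time reductions from multivariate to bi- and univariate integral polynomial factorization. \emph{SIAM J. Comput.}, 1985.
\bibitem[Kay12]{Kay12} N.~Kayal. An exponential lower bound for the sum of powers of bounded degree polynomials. \emph{ECCC} TR12-081, 2012.
\bibitem[KI04]{KI04} V.~Kabanets and R.~Impagliazzo. Derandomizing polynomial identity tests means proving circuit lower bounds. \emph{Comput. Complexity}, 2004.
\bibitem[KLSS14]{KLSS14} N.~Kayal, N.~Limaye, C.~Saha and S.~Srinivasan. An exponential lower bound for homogeneous depth four arithmetic formulas. \emph{FOCS}, 2014.
\bibitem[KSS15]{KSS15} S.~Kopparty, S.~Saraf and A.~Shpilka. Equivalence of polynomial identity testing and polynomial factorization. \emph{Comput. Complexity}, 2015.
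\bibitem[KST26]{KST26} N.~Kaplan, A.~Shpilka and Y.~Tal. PIT and reconstruction for sums of powers. arXiv:2611.07106.
\bibitem[LLL82]{LLL82} A.~K.~Lenstra, H.~W.~Lenstra and L.~Lov\'asz. Factoring polynomials with rational coefficients. \emph{Math. Ann.}, 1982.
\bibitem[LST21]{LST21} N.~Limaye, S.~Srinivasan and S.~Tavenas. Superpolynomial lower bounds against low-depth algebraic circuits. \emph{FOCS}, 2021.
\bibitem[Nis91]{Nis91} N.~Nisan. Lower bounds for non-commutative computation. \emph{STOC}, 1991.
\bibitem[Nis92]{Nis92} N.~Nisan. Pseudorandom generators for space-bounded computation. \emph{Combinatorica}, 1992.
\bibitem[OAI26]{OAI26} OpenAI. Homogeneous depth-five lower bounds for iterated matrix multiplication. Preprint, 2026. Cited from memory, for attribution only.
\bibitem[RS05]{RS05} R.~Raz and A.~Shpilka. Deterministic polynomial identity testing in non-commutative models. \emph{Comput. Complexity}, 2005.
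\end{thebibliography}

\end{document}
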